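\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
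\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\iw}{\mathfrak i}
\newcommand{\bfa}{\mathbf a}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\Abar}{\overline A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\DB}[1]{[\![#1]\!]}
\newcommand{\DP}[1]{(\!(#1)\!)}
\newcommand{\RG}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\val}{val}

\title[Local models and deformation rings under optimal genericity]{Unibranch local models and tamely potentially crystalline deformation rings under optimal genericity}
\author{Claude}
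\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Le--Le Hung--Levin--Morra (for $\GL_n$) and Lee (for $\GSp_4$) proved that local models are unibranch at torus fixed points, and that tamely potentially crystalline deformation rings of tame representations are domains, when the inertial type avoids the zeros of an inexplicit polynomial. We remove this polynomial. Let $K/\Q_p$ be any finite extension, $G$ a split reductive group with simply connected derived group, and $\lam$ a regular Hodge type. We prove that the deformation ring is a domain or zero as soon as the type is $(h_\lam+1)$-generic, and we show that this bound is optimal. This proves a conjecture of Le--Le Hung--Levin--Morra. For irregular $\lam$ we prove the same statements for all but finitely many primes $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

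\subsection{Background}
Let $K/\Q_p$ be a finite extension, $G$ a split connected reductive group, and $\rhobar:G_K\to G(\F)$ a continuous representation over a finite field of characteristic $p$. The potentially crystalline lifts of $\rhobar$ with Hodge type $\lam$ and inertial type $\tau$ are parameterized by a ring $R^{\lam,\tau}_{\rhobar}$ \cite{Kis08,BG}. The Taylor--Wiles--Kisin method propagates automorphy along irreducible components of its spectrum, so it is most effective when this ring is a domain.

Suppose that $K$ is unramified, $\lam$ is regular, and $\rhobar$ and $\tau$ are tame. For sufficiently generic $\tau$, the ring $R^{\lam,\tau}_{\rhobar}$ is a domain or zero. This was proved by Le--Le Hung--Levin--Morra for $\GL_n$ \cite[Theorem 7.3.2]{LLHLM} and by Lee for $\GSp_4$ \cite[Corollary 1.3.2]{Lee}. In both cases it is deduced from the fact that a projective variety $M(\lam,\nabla_\bfa)$, the local model, is unibranch at its torus fixed points (\cite[Theorem 3.7.1]{LLHLM}, \cite[Theorem 1.3.1]{Lee}). Their results on the Breuil--M\'ezard conjecture, Serre weights and modularity lifting rest on this fact.

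In these theorems, ``sufficiently generic'' means that the parameters of $\tau$ avoid the zeros modulo $p$ of a certain polynomial. The polynomial comes from a spreading out argument and from Elkik's approximation theorem, and it is not known explicitly. It is conjectured in \cite[\S1.3]{LLHLM} that it suffices for $\tau$ to be deep enough in its alcove, with a depth that is allowed to depend on the singularities of the models. The cases of the conjecture recorded there are $\GL_2$ and $\GL_3$ in the smallest regular weight, together with certain special charts. Le--Le Hung--Lee have since proved Serre weight conjectures for $\GSp_4$ with explicit genericity, by a method that avoids the domain property; they list that property as open \cite[\S1.2]{LLHL}. We prove the conjecture with the best possible depth. We also allow general groups, ramified fields and irregular weights.

\subsection{Local models}
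Let $e$ be the ramification index of $K$ and $\cJ$ the set of embeddings of its residue field. A Hodge type is a tuple $\lam=(\lam_\sigma)$ of dominant cocharacters, indexed by the embeddings $\sigma$ of $K$. We put
\[
h_{\lam_\sigma}=\max_{\alpha\in\Phi}\RG{\alpha,\lam_\sigma},\qquad h_\lam=\max_{j\in\cJ}\sum_{\sigma\mid j}h_{\lam_\sigma}.
\]
The local model depends on $\lam$ and on a parameter $\bfa\in\ft(\cO)^\cJ$ (Definition \ref{def:model}). An element $\bfa$ of $\ft$, or a tuple of such elements, is \emph{$m$-generic} if $\RG{\alpha,\bfa}-n$ is a unit for all roots $\alpha$ and all integers $n$ with $|n|\le m$. In Proposition \ref{prop:irregular} we define a positive integer $N(G,e,h)$, divisible by $e$, which depends only on $G$ and the integers $e,h$. Our results hold under the following hypothesis.
\begin{equation}\label{eq:H}\tag{H}
\text{Either $\lam$ is regular, or $p\nmid N(G,e,h_\lam)$.}
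\end{equation}

\begin{thm}[\S\ref{sec:models}]\label{thm:A}
Assume \eqref{eq:H}. If $p>h_\lam$ and $\bfa$ is $h_\lam$-generic, then the completed local ring of $M(\lam,\nabla_\bfa)$ at each $T^\cJ$-fixed point of its special fiber is a domain.
\end{thm}

\subsection{Deformation rings}
Genericity of a tame type has its usual combinatorial meaning: $\tau$ is \emph{$m$-generic} if $\tau\simeq\tau(s,\mu)$ with $m<\RG{\alpha,\mu_j}<p-m$ for all $j$ and all positive roots $\alpha$ (see \S\ref{sub:types}).

\begin{thm}[Theorem \ref{thm:main}]\label{thm:B}
Assume \eqref{eq:H} and that the derived group of $G$ is simply connected. Let $\tau$ be an $(h_\lam+1)$-generic tame inertial type and let $\rhobar:G_K\to G(\F)$ be tamely ramified. Then $R^{\lam,\tau}_{\rhobar}$ is a domain or zero.
\end{thm}

For unramified $K$ and the smallest regular weight, the hypothesis is that $\tau$ is $4$-generic for $\GSp_4$ and $n$-generic for $\GL_n$. No genericity is imposed on $\rhobar$. The bound cannot be lowered for any non-central weight.

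\begin{thm}[\S\ref{sec:sharp}]\label{thm:C}
Let $K=\Q_p$, and let $G=\GL_n$, or $G=\GSp_4$ and $n=4$. Let $\lam$ be non-central and $p\ge n(h_\lam+1)$. Then there are an $h_\lam$-generic type $\tau$ and a tame $\rhobar$ such that $R^{\lam,\tau}_{\rhobar}$ is nonzero and is not a domain.
\end{thm}

\begin{rmk}
For regular $\lam$ all of our hypotheses are explicit. For irregular $\lam$ the conditions on $\bfa$ and $\tau$ are the same, but we do not compute $N(G,e,h)$, and we do not know whether any prime really has to be excluded.
\end{rmk}

\begin{rmk}[Modularity lifting]
In the proof of the modularity lifting theorem \cite[Theorem 6.3.1]{Lee} for $\GSp_4$ over totally real fields, the polynomial is needed only to know that the deformation rings at $p$ are domains. By Theorem \ref{thm:B}, that hypothesis can be replaced by $(h_{\lam+\eta}+1)$-genericity, where $\lam+\eta$ is the Hodge type in the notation used there. Over $\Q$, a modularity lifting theorem with a larger explicit bound is proved by other means in \cite{LLHL}.
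\end{rmk}

\subsection{Methods}
As in \cite{LLHLM}, we replace the uniformizer by a variable $t$. This gives a family over $\cO[t]$ in which every torus fixed point is the vertex of a cone. In \cite{LLHLM,Lee} the cone structure is used in equal characteristic, and the result is then spread out. We use it directly over $\cO$. If the fiber at $(\varpi,t)=0$ has the expected dimension, then graded Noether normalization makes the tube of the fixed point a finite flat cover of an open polydisc. The preimage of a suitable smaller closed polydisc has good reduction: its reduction is an open subset of a product of flag varieties. So this preimage is connected, and hence so is the tube.

For regular $\lam$, the dimension bound follows from a tangent space computation, extending \cite[Theorem 4.2.4]{LLHLM}. For irregular $\lam$ that bound is too weak, and we use a residue pairing to show that the fiber dimension cannot jump as $\bfa$ varies in characteristic zero. To pass to deformation rings, we remove the error term in the monodromy condition by a gauge transformation. This takes the place of Elkik's theorem. All arguments are local.

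\subsubsection*{Organization of the paper}
Section \ref{sec:models} proves Theorem \ref{thm:A}. Section \ref{sec:galois} relates local models to deformation rings and proves Theorem \ref{thm:B}. Section \ref{sec:sharp} proves Theorem \ref{thm:C}.

\subsection{Notation}
Let $k$ be the residue field of $K$ and $f=[k:\F_p]$. The coefficient field $E/\Q_p$ is finite and sufficiently large, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. To prove that one of our rings is a domain we may enlarge $E$, and we do so freely. We write $\cO'$ for the integers of a variable finite extension $E'/E$. We identify $\cJ=\mathrm{Hom}(W(k),\cO)$ with $\Z/f\Z$ by $\sigma_j=\sigma_0\circ\varphi^{-j}$, and write $\sigma\mid j$ if $\sigma:K\to E$ extends $\sigma_j$.

The group $G$ is split connected reductive over $\Z$ and is not a torus. Fix a Borel subgroup $B=TU$, with opposite $\overline B$. Write $\fg,\fb,\ft,\fu$ for the Lie algebras, $\Phi\supset\Phi^+$ for the roots, $e_\alpha$ for root vectors, and $W$ for the Weyl group. We choose representatives $\dot s\in G(\Z)$ for $s\in W$, and represent the extended affine Weyl group $\widetilde W$ by the elements $\dot sv^\nu$.

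In Theorems \ref{thm:A} and \ref{thm:B} we have $p\nmid e$, because $e\le h_\lam<p$ when $\lam$ is regular. We assume $p\nmid e$ throughout, and fix a uniformizer $\pi$ of $K$ with $\pi^e\in W(k)$. Put $\pi_\sigma=\sigma(\pi)$ and
\[
Q_j=\prod_{\sigma\mid j}(v-\pi_\sigma),\qquad \Pi_j=\prod_{\sigma\mid j}(v-\pi_\sigma)^{h_{\lam_\sigma}},\qquad h=h_\lam=\max_j\deg\Pi_j .
\]

Let $x\in X_*(T)_\Q$ satisfy $0<\RG{\alpha,x}<1$ for $\alpha\in\Phi^+$. The \emph{standard vectors} of $\fg[v^{\pm1}]$ are the $v^ne_\alpha$ and the $v^nH$, with $H$ in a fixed basis of $\ft$. Their \emph{depths} are $n+\RG{\alpha,x}$ and $n$. The depth of a Laurent series is the least depth occurring in it. The standard vectors of depth $\ge0$, resp.\ $>0$, span the free $\Z[v]$-modules
\[
\iw=\{X\in\fg[v]:X(0)\in\fb\},\qquad \iw^+=\{X\in\fg[v]:X(0)\in\fu\},
\]
which do not depend on $x$. We use the same symbols for their base changes. In \S\ref{sec:models} the point $x$ is arbitrary; in \S\ref{sec:galois} it is determined by $\tau$.

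The gauge action and its linearization at $\bfa\in\ft$ are
\[
g*X=v\frac{dg}{dv}g^{-1}+\Ad(g)X,\qquad \partial_\bfa X=v\frac{dX}{dv}+[X,\bfa].
\]
The first is a left action, and $(g(1+\eps X))*\bfa=g*\bfa+\eps\Ad(g)\partial_\bfa X$ when $\eps^2=0$.

\section{The geometry of local models}\label{sec:models}

Theorem \ref{thm:A} is the combination of Propositions \ref{prop:criterion}, \ref{prop:regular} and \ref{prop:irregular} below.

\subsection{Global affine flag varieties}
Let $S_0$ be a Noetherian domain of characteristic zero in which $h!$ is invertible, and let $t_1,\dots,t_e\in S_0$ be distinct and nonzero. Fix $\bfa\in\ft(S_0)$ and dominant cocharacters $\lam_1,\dots,\lam_e$ with $\sum h_{\lam_i}\le h$. Put $Q=\prod(v-t_i)$ and $\Pi=\prod(v-t_i)^{h_{\lam_i}}$.

Let $\Fl_Q$ classify $G$-torsors on the $v$-line with a trivialization away from $Q=0$ and a reduction to $B$ along $v=0$. It is a flag bundle over a Beilinson--Drinfeld Grassmannian, so it is ind-projective over $S_0$ (see \cite[\S3.1]{Zhu}). For an $S_0$-algebra $S$, let $S[v]^\wedge$ be the $vQ$-adic completion of $S[v]$. Then $\Fl_Q$ is the \'etale sheafification of
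\[
S\mapsto\cI(S)\backslash G(S[v]^\wedge[1/Q]),\qquad \cI(S)=\{g\in G(S[v]^\wedge):g(0)\in B(S)\}.
\]
We write $[g]$ for the class of $g$. Where all $t_i$ vanish, $\Fl_Q$ is the affine flag variety $\Fl$, whose $T$-fixed points are the elements of $\widetilde W$. Where the $t_i$ and their differences are invertible, $\Fl_Q=(B\backslash G)\times\prod_i\Gr$, the $i$-th affine Grassmannian being formed at $v=t_i$. Over this second locus there is a closed immersion
\[
\iota_\bfa:\prod_iP_{\lam_i}\backslash G\to\Fl_Q,\qquad (\gamma_i)\mapsto\Big(1,\big((v-t_i)^{\lam_i}\gamma_i\,(v/t_i)^{-\bfa}\big)_i\Big).
\]
Here $P_{\lam_i}$ is the parabolic subgroup stabilizing $(v-t_i)^{\lam_i}\in\Gr$. The $T$-valued binomial series $(v/t_i)^{-\bfa}$ is needed only modulo $(v-t_i)^{h_{\lam_i}}$, so it makes sense because $h!$ is invertible. Let $\Gr_{\lam_i}$ denote the Schubert cell.

\begin{lemma}\label{lem:fixed}
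Work over a field of characteristic zero in which the $t_i$ are distinct and nonzero. A point $[g]$ of $\{1\}\times\prod\Gr_{\lam_i}$ is in the image of $\iota_\bfa$ if and only if $g*\bfa$ has at most a simple pole at each $t_i$. In that case $g(1+\eps X)$ is tangent to the image, in the factors $\Gr$, if and only if $\Ad(g)\partial_\bfa X$ has at most a simple pole at each $t_i$.
\end{lemma}
\begin{proof}
Work at one point $t_i$. Right translation by $(v/t_i)^{\bfa}$ reduces us to $\bfa=0$. The conditions then define the zero scheme of the vector field on $\Gr$ that generates loop rotation about $t_i$. In characteristic zero this is the fixed scheme of loop rotation, which is the disjoint union of the $G$-orbits of the points $(v-t_i)^\nu$ for dominant $\nu$.
\end{proof}

\begin{lemma}\label{lem:bounds}
Let $[g]$ be an $S$-point of the closure in $\Fl_Q$ of $\{1\}\times\prod\Gr_{\lam_i}$, the latter being taken over $\mathrm{Frac}(S_0)$.
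\begin{enumerate}
\item The operators $\Pi\Ad(g^{\pm1})$ preserve the depth filtration, and $Q\Pi\,(g*\bfa-\bfa)\in\iw^+$.
\item For each character $\chi$ of $G$, we have $\chi(g)\in\prod(v-t_i)^{\RG{\chi,\lam_i}}(S[v]^\wedge)^\times$.
\item If $[g]$ is in the closure of the image of $\iota_\bfa$, then $Q\,(g*\bfa-\bfa)\in\iw^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each assertion is invariant under $\cI$, and says that certain elements of $S[v]^\wedge[1/vQ]$ lie in $S[v]^\wedge$. These are closed conditions, so we may check them over $\mathrm{Frac}(S_0)$. There they hold at $v=0$ because the component in $B\backslash G$ is $1$. They hold at $t_i$ by the definitions of $\Gr_{\lam_i}$ and $\iota_\bfa$.
\end{proof}

\begin{lemma}\label{lem:partial}
Suppose that $h!\in S^\times$ and that $\bfa\in\ft(S)$ is $h$-generic. Then $\partial_\bfa$ multiplies each standard vector of nonzero depth in $[-h,h]$ by a unit. In particular $\partial_\bfa:\iw^+\to\iw^+/\Pi\iw^+$ is surjective.
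\end{lemma}
\begin{proof}
The eigenvalue is $n-\RG{\alpha,\bfa}$ on $v^ne_\alpha$ and $n$ on $v^nH$, and $|n|\le h$ in the given range. The standard vectors of depth in $(0,\deg\Pi]$ form a basis of $\iw^+/\Pi\iw^+$.
\end{proof}

We now take $S_0=\cO$ and apply this to each $Q_j$.

\begin{defn}\label{def:model}
Let $\bfa\in\ft(\cO)^\cJ$. Inside $\prod_j\Fl_{Q_j}$, let $M(\le\lam)$ be the closure of $\{1\}\times\prod_\sigma\Gr_{\lam_\sigma,E}$, and let $M(\lam,\nabla_\bfa)$ be the closure of the image of $\prod_j\iota_{\bfa_j}$ over $E$.
\end{defn}

The scheme $M(\lam,\nabla_\bfa)$ is flat and projective over $\cO$, of relative dimension $d_\lam=\sum_\sigma\dim P_{\lam_\sigma}\backslash G$. For unramified $K$ and $\pi=-p$, Lemma \ref{lem:fixed} identifies it with the product of local models considered in \cite{LLHLM} and \cite[\S3.4]{Lee}.

\subsection{A criterion for the unibranch property}
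Assume $p>h$. Let $\pi_0$ be one of the $\pi_\sigma$ and put $c_\sigma=\pi_\sigma/\pi_0\in\cO^\times$. For fixed $j$, the $c_\sigma$ with $\sigma\mid j$ form a coset of $\mu_e$, so their differences are units. We repeat the above construction over $S_0=\cO[t]$ with the points $c_\sigma t$ in place of $\pi_\sigma$. Let $Y$ be the closure of the image of $\prod_j\iota_{\bfa_j}$. It is integral and projective over $\cO[t]$, and
\begin{equation}\label{eq:smooth}
Y[1/t]\simeq\prod_\sigma(P_{\lam_\sigma}\backslash G)_{\cO[t^{\pm1}]}.
\end{equation}
The local model $M=M(\lam,\nabla_\bfa)$ is the $\cO$-flat part of the fiber at $t=\pi_0$. Let $Y_0\subset\Fl^\cJ_\F$ be the fiber at $(\varpi,t)=0$.

\begin{prop}\label{prop:criterion}
If $\dim Y_0\le d_\lam$, then $\widehat\cO_{M,z}$ is a domain for every $z\in\widetilde W^\cJ\cap M(\F)$.
\end{prop}
\begin{proof}
Write $d=d_\lam$.

\emph{Step 1: a positive grading.} This step is the cone construction of \cite[\S3.4]{LLHLM}, carried out over $\cO$. Choose $x'_j\in X_*(T)_\Q$ in the alcove attached to $\Ad(z_j^{-1})\iw$. Thus $v^ne_\alpha\notin\Ad(z_j^{-1})\iw$ exactly when $n+\RG{\alpha,x'_j}<0$. Choose an integer $\ell>0$ such that all $\ell x'_j$ are cocharacters, and let $\Gm$ act by
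\[
\zeta\cdot\big(t,(g_j(v))_j\big)=\big(\zeta^\ell t,\,(g_j(\zeta^{-\ell}v)\,\zeta^{\ell x_j'})_j\big).
\]
The formula for $\iota_\bfa$ shows that $Y$ is stable. The point $z\in Y_0$ is fixed. The tangent space of $\Fl_\F$ at $z_j$ is $\fg(\F\DP v)/\Ad(z_j^{-1})\iw$. Its weights are $-\ell(n+\RG{\alpha,x'_j})$ on $v^ne_\alpha$ and $-\ell n$ on $v^nH$, and they are all positive. The weight of $t$ is positive as well.

There is a $\Gm$-linearized ample line bundle on $Y$, built from determinant line bundles and the relative anticanonical bundles of the flag bundles. Choose a homogeneous section of a power of it that does not vanish at $z$. Its nonvanishing locus is a stable affine open subscheme $\Spec\cA$. We grade the domain $\cA$ so that $t$ has degree $\ell$. Let $\fm$ be the maximal ideal of $z$. Then $\fm/\fm^2$ is spanned by $\varpi$ and by elements of positive degree. So each $\cA/\fm^n$ has no part of negative degree, and its part of degree zero is a quotient of $\cO$. As $\bigcap\fm^n=0$, we obtain $\cA=\bigoplus_{n\ge0}\cA_n$ with $\cA_0=\cO$.

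\emph{Step 2: a finite flat map.} The graded $\F$-algebra $\cA/(\varpi,t)$ has dimension at most $d$. Choose homogeneous $y_1,\dots,y_d\in\cA$, of degrees $n_i>0$, such that this algebra is finite over $\F[y]=\F[y_1,\dots,y_d]$. Each $\cA_n$ is finite over $\cO$, so the graded Nakayama lemma shows that $\cA$ is finite over $\cO[t,y]$.

Put $C=(\cA/(t-\pi_0))[1/p]$. By \eqref{eq:smooth} it is smooth of pure dimension $d$ over $E$. It is finite over $E[y]$, hence flat over $E[y]$. Since $z$ is the only point of $\Spec\cA/(t-\pi_0)$ above $(\varpi,y)$, we have
\[
\widehat\cO_{M,z}\subset\widehat\cO_{M,z}[1/p]=C\otimes_{E[y]}\cO\DB y[1/p].
\]

\emph{Step 3: rescaling.} Enlarge $\cO$ so that $\pi_0=\gamma^\ell$ with $\gamma\in\cO$. Multiplication by $\gamma^n$ on $\cA_n$ is an automorphism of $\cA[1/p]$ that takes $t-\pi_0$ to $\pi_0(t-1)$. It gives an isomorphism $C\simeq(\cA/(t-1))[1/p]$ lying over the substitution $y_i\mapsto\gamma^{n_i}y_i$. Because $n_i>0$, this substitution extends to an injection of $\cO\DB y$ into the $p$-adic completion $\cO\RG y$ of $\cO[y]$. By the flatness of $C$ we obtain an injection
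\[
C\otimes_{E[y]}\cO\DB y[1/p]\hookrightarrow(\cA/(t-1))\otimes_{\cO[y]}\cO\RG y[1/p]=(\cA/(t-1))^{\wedge_p}[1/p].
\]
By \eqref{eq:smooth}, $\Spec\cA/(t-1)$ is open in a product of flag varieties over $\cO$. So $(\cA/(t-1))^{\wedge_p}$ is flat and $\varpi$-adically separated, and its reduction modulo $\varpi$ has no zero divisors. It therefore has no zero divisors, and the same is true of $\widehat\cO_{M,z}$.
\end{proof}

\subsection{The special fiber for regular weights}
For $e=1$ and $G=\GL_n$ or $\GSp_4$, the next bound follows from \cite[Theorem 4.2.4]{LLHLM} and \cite[\S3.5]{Lee}.

\begin{prop}\label{prop:regular}
If $p>h$ and $\bfa$ is $h$-generic, then $\dim Y_0\le ef\,|\Phi^+|$. For regular $\lam$ this number equals $d_\lam$.
\end{prop}
\begin{proof}
We treat one $j$ at a time. By Lemma \ref{lem:bounds}, the image of $Y_0$ in $\Fl_\F$ lies in the closed locus
\[
Z=\{[g]:g*\bfa-\bfa\in v^{-e}\iw^+\},
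\]
and it meets only the cells $\cI\backslash\cI w\cI$ for which $\Ad(w)$ lowers depth by at most $h$. We bound the tangent space of the intersection of $Z$ with such a cell at a geometric point $[wb]$, where $b\in\cI$.

Put $\Lambda=\Ad(w^{-1})\iw$ and $\Lambda'=v^{-e}\Ad(w^{-1})\iw^+\supset\Lambda$. The tangent vectors to the cell are the $w(1+\eps X)b$ with $X\in\iw/(\iw\cap\Lambda)$. Those tangent to $Z$ form the kernel of
\[
\iw/(\iw\cap\Lambda)\to\iw/(\iw\cap\Lambda'),\qquad X\mapsto v\frac{dX}{dv}+[X,b*\bfa].
\]
Since $b*\bfa\in\bfa+\iw^+$, this operator is $\partial_\bfa$ plus an operator that strictly increases depth. The target has a basis of vectors $v^ne_\alpha$ of depth in $(0,h)$. So the map is surjective by Lemma \ref{lem:partial}, and its kernel has the same dimension as $(\iw\cap\Lambda')/(\iw\cap\Lambda)$.

The torus contributes nothing to this quotient. A root $\alpha$ contributes at most $e$, and it contributes only if the $\alpha$-part of $\iw$ is not contained in $\Lambda$. For both $\iw$ and $\Lambda$, the least exponents of $v$ in the $\alpha$-part and the $(-\alpha)$-part add up to $1$. Hence at most one of $\pm\alpha$ contributes, and the dimension is at most $e|\Phi^+|$.
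\end{proof}

\subsection{The special fiber for irregular weights}

\begin{prop}\label{prop:irregular}
There is a positive integer $N(G,e,h)$, divisible by $e\cdot h!$, with the following property. If $p\nmid N(G,e,h)$, $h_\lam=h$ and $\bfa$ is $h$-generic, then $\dim Y_0\le d_\lam$.
\end{prop}

We deduce this from a statement in characteristic zero. Fix $\lam_1,\dots,\lam_e$ with $\sum h_{\lam_i}\le h$, and put $d=\sum\dim P_{\lam_i}\backslash G$. Let $\cB$ be the affine scheme over $\Z[\zeta_e,1/(e\cdot h!)]$ of pairs $(t,\bfa)\in\mathbf A^1\times\ft$ with $\bfa$ $h$-generic. Put $t_i=\zeta_e^it$, and let $\cY\to\cB$ be the closure of the image of $\iota_\bfa$.

\begin{lemma}\label{lem:equidim}
All fibers of $\cY_\C\to\cB_\C$ have dimension at most $d$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:irregular}]
Since $\cY\to\cB$ is proper, the points with fiber of dimension $>d$ form a closed subset of $\cB$. By Lemma \ref{lem:equidim} it has no point of characteristic zero, so it lies over finitely many primes. Adding central cocharacters to the $\lam_i$ does not change $\cY$ up to isomorphism, and modulo this operation there are finitely many tuples $(\lam_i)$. Let $N(G,e,h)$ be the product of $e\cdot h!$ and all the primes that occur. After rescaling $t$ by a unit, the image of $Y$ in the $j$-th factor lies in a base change of one of the schemes $\cY$. Summing over $j$ gives the bound.
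\end{proof}

We prove Lemma \ref{lem:equidim} by lifting the coordinate vector fields of $\ft$ to bounded vector fields on $\cY$. The principle that such lifts prevent fibers from jumping is familiar from equisingularity theory; compare \cite{Hir}.

\begin{proof}[Proof of Lemma \ref{lem:equidim}]
We work over $\C$. Suppose that the fiber over a closed point $b_0$ has an irreducible component $Z$ of dimension $>d$. Then $t(b_0)=0$.

\emph{Step 1: a valuation.} By flattening \cite[Th\'eor\`eme 5.2.2]{RG}, there is a proper birational map $\cB'\to\cB$ such that the strict transform $\cY'$ of $\cY$ is flat over $\cB'$. We may assume that $\cB'$ is normal and that the preimage of $b_0$ is a Cartier divisor $\Delta$. Since $\cY'\to\cY$ is surjective, $Z$ is the image of a component $Z'$ of the preimage of $\Delta$ in $\cY'$. By flatness, $Z'$ dominates a component $\Delta_0$ of $\Delta$, with relative dimension $d$.

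Choose an \'etale map $\Spec\cA\to\cY$ whose image meets $Z$ and over which the tautological point has a representative $g\in G(\cA[v]^\wedge[1/Q])$. Let $\cV$ be the local ring of the normalization of $\cY'\times_\cY\Spec\cA$ at a point above the generic point of $Z'$. It is a discrete valuation ring with a map $\cA\to\cV$. Its fraction field $F$ is finite over $\C(\cY)$. Call a derivation $\fd$ of $F$ \emph{integral} if $\fd(\cA)\subset\cV$.

Let $\Omega\subset\Omega_{F/\C}$ be the $\cV$-lattice spanned by the forms $dy/y$ with $y\in F^\times$. The residue characteristic is zero. So a basis of $\Omega$ is given by $dy/y$, for any nonzero $y\in\fm_\cV$, together with the differentials of lifts of any transcendence basis of the residue field. We may take $y$ in $\C(\cB)$. We may also take the lifts to consist of elements of $\C(\cB)$ and of $\cA$, because $\C(Z')$ is generated by $\C(\Delta_0)$ and $\C(Z)$. Hence
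\begin{equation}\label{eq:log}
\text{if $\fd$ is integral and $\C(\cB)$-linear, then $\fd y/y\in\cV$ for all $y\in F^\times$.}
\end{equation}

\emph{Step 2: derivations and polar parts.} Write $\iw_\cV,\iw^+_\cV$ for the base changes of $\iw,\iw^+$ to $\cV[v]^\wedge$, and similarly for $F$. The space of polar parts at the $t_i$ is $\cP=\iw_F[1/Q]/\iw_F$. It contains the lattice $\cP_\cV=\iw_\cV[1/Q]/\iw_\cV$. Since $g(0)\in B(F)$, a $\C(t)$-linear derivation $\fd$ of $F$ has a polar part $[\fd]=[(\fd g)g^{-1}]\in\cP$. It is determined by $[\fd]$ and $\fd\bfa$.

Such a derivation is integral if and only if $[\fd]\in\cP_\cV$ and $\fd\bfa\in\ft(\cV)$. Necessity is clear. Conversely, let $X\in\iw_\cV[1/Q]$ represent $[\fd]$. Then $((1+\eps X)g,\bfa+\eps\fd\bfa)$ extends the $F[\eps]$-point $\fd$ to a $\cV[\eps]$-point. This point lies in the closed subscheme $\cY$, and it lifts to the \'etale scheme $\Spec\cA$.

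We now differentiate the formula for $\iota_\bfa$. The $\C(\cB)$-linear derivations correspond to the subspace $\cT\subset\cP$ of polar parts of tuples $(\Ad(g)X_i)_i$, where $X_i\in\fg(F\DB{v-t_i})$ and $\partial_\bfa X_i=0$. For $H\in\ft(\C)$, the $\C(t)$-linear derivations with $\fd\bfa=H$ correspond to the coset $l_H+\cT$, where
\[
l_H=\big[\big(-\Ad(g)H\cdot\log(v/t_i)\big)_i\big].
\]

\emph{Step 3: we show that $l_H\in\cT+\cP_\cV$.} Fix a nondegenerate invariant symmetric form $(\ ,\ )$ on $\fg$. The pairing
\[
\RG{\theta,X}=\sum_i\Res_{v=t_i}(\theta,X)\frac{dv}v
\]
between $\iw^+_\cV/Q^n\iw^+_\cV$ and $Q^{-n}\iw_\cV/\iw_\cV$ is perfect for every $n$. So it suffices to show that $\RG{\theta,l_H}\in\cV$ for each $\theta\in\iw_\cV^+$ that annihilates $\cT$.

Put $\psi=\Ad(g^{-1})\theta$. It lies in $\Pi^{-1}\iw^+_\cV$ by Lemma \ref{lem:bounds}. The condition on $\theta$ says that $\Ad((v/t_i)^{-\bfa})\psi\,dv/v$ has no residue at $t_i$. Hence $\psi=\partial_\bfa X_i$ for some $X_i\in\fg(F\DP{v-t_i})$, with a pole of order at most $h_{\lam_i}$.

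Every class in $\Pi^{-1}\iw_F/\iw_F$ has a unique rational representative in $\Pi^{-1}(\iw\otimes F)$ whose expansion at $v=\infty$ involves only standard vectors of negative depth. Since $\Pi$ is monic, the class lies in $\cP_\cV$ if and only if the coefficients of depth in $[-\deg\Pi,0)$ lie in $\cV$, and then the representative lies in $\Pi^{-1}\iw_\cV$. Let $X$ be this representative for the polar parts of the $X_i$. Then $\partial_\bfa X$ is the representative for $\psi$. By Lemma \ref{lem:partial} we get $X\in\Pi^{-1}\iw_\cV$, and then $\psi-\partial_\bfa X\in\iw_\cV^+$. By the same lemma, after adding an element of $\iw^+_\cV$ to $X$ we have
\[
\partial_\bfa X\equiv\psi\pmod{\Pi\iw_\cV^+}.
\]

Now $\Ad(g)\partial_\bfa X$ has no poles. By Lemma \ref{lem:fixed}, the polar part of $\Ad(g)X$ lies in $\cT$, and it clearly lies in $\cP_\cV$. It is therefore $[\fd]$ for an integral $\C(\cB)$-linear derivation $\fd$, and
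\[
(\fd g)g^{-1}-\Ad(g)X\in\iw_\cV .
\]
Evaluate at $v=0$ and project from $\fb$ to $\ft$. The first term gives the logarithmic derivative of the image of $g(0)$ in $T(F)$, which is in $\ft(\cV)$ by \eqref{eq:log}. So the $\ft$-component of $X(0)\in\fb(F)$ is in $\ft(\cV)$, and $(X(0),H)\in\cV$.

The form $(\psi,H)\,dv/v-d(X,H)$ is regular at each $t_i$. Integrating by parts,
\[
\RG{\theta,l_H}=-\sum_i\Res_{t_i}\log(v/t_i)\,d(X,H)=\sum_i\Res_{t_i}(X,H)\frac{dv}v .
\]
The form $(X,H)\,dv/v$ has coefficients in $\cV[v]^\wedge[1/vQ]$, so the sum of its residues at $0$ and at all the $t_i$ lies in $\cV$. Its residue at $0$ is $(X(0),H)\in\cV$. This proves that $\RG{\theta,l_H}\in\cV$.

\emph{Step 4: conclusion.} Let $a_1,\dots,a_m$ be affine coordinates on $\ft$ that vanish at $b_0$. By Steps 2 and 3 there are integral derivations $\fd_1,\dots,\fd_m$ with $\fd_it=0$ and $\fd_ia_{i'}=\delta_{ii'}$. Since $\dim Z>d$, we can choose $y_0,\dots,y_d\in\cA$ with algebraically independent images in $\cV/\fm_\cV$. Then $dt/t,dy_0,\dots,dy_d$ are linearly independent in $\Omega/\fm_\cV\Omega$. On the other hand $da_i=a_i\cdot da_i/a_i\in\fm_\cV\Omega$. So the $d+2$ forms
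\[
\frac{dt}t,\qquad dy_n-\sum_i\fd_i(y_n)\,da_i\quad(0\le n\le d)
\]
are linearly independent over $F$. They are annihilated by the $m$ independent derivations $\fd_i$. This contradicts $\dim_F\Omega_{F/\C}=d+1+m$.
\end{proof}

\section{Breuil--Kisin modules and deformation rings}\label{sec:galois}

In this section the derived group of $G$ is simply connected. All functors are covariant, and the cyclotomic character $\cyc$ has Hodge--Tate weight $-1$. The other usual conventions replace $\lam$ by $-w_0\lam$ or $\tau$ by its inverse, which does not affect our hypotheses.

The framed deformation ring $R^{\lam,\tau}_{\rhobar}$ is reduced and $\cO$-flat, and its $\cO'$-points are the potentially crystalline lifts of type $(\lam,\tau)$. If it is nonzero, it has dimension $1+\dim G+d_\lam$ \cite[Theorem A]{BG}. We often use that an element of a reduced flat complete local Noetherian $\cO$-algebra with residue field $\F$ is zero if it vanishes at all $\cO'$-points.

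\subsection{Tame inertial types}\label{sub:types}
Let $(s,\mu)\in W^\cJ\times X_*(T)^\cJ$. The equations
\[
p\,x_{j-1}=\mu_j+s_jx_j\qquad(j\in\cJ)
\]
have a unique solution with $x_j\in X_*(T)\otimes\Z_{(p)}$. Choose a finite unramified extension $K'/K$, with residue field $k'$, such that $e_Lx_j\in X_*(T)$ for all $j$, where $e_L=|k'|-1$. Put $L=K'(\pi_L)$ with $\pi_L^{e_L}=\pi$. Let $\omega:I_K\to\cO^\times$ be the character $g\mapsto g(\pi_L)/\pi_L$, composed with an embedding of $W(k')$ that extends $\sigma_0$. We define $\tau(s,\mu)=(-e_Lx_0)\circ\omega$. For each $j$ it is conjugate to $(-e_Lx_j)\circ\omega^{p^{-j}}$. The resulting notion of an $m$-generic type is the one in \cite{LLHLM,Lee}, where our $\mu$ is written $\mu+\eta$.

From now on $\tau=\tau(s,\mu)$ with $h+1<\RG{\alpha,\mu_j}<p-h-1$ for all $\alpha\in\Phi^+$. We put
\[
\bfa_j=-x_j,\qquad\delta=\frac{h+1}{p-1}.
\]
As $\bfa_j\equiv s_j^{-1}\mu_j\pmod p$, the parameter $\bfa$ is $h$-generic. The following is the precise form of Theorem \ref{thm:B}.

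\begin{thm}\label{thm:main}
Assume \eqref{eq:H}. Let $\rhobar$ be tame, and suppose that $R=R^{\lam,\tau}_{\rhobar}$ is nonzero. After enlarging $E$, there are a $T^\cJ$-fixed point $z\in M(\lam,\nabla_\bfa)(\F)$ and an isomorphism
\[
R\DB{X_1,\dots,X_{f\dim T}}\simeq\widehat\cO_{M(\lam,\nabla_\bfa),z}\DB{X_1,\dots,X_{f\dim T+\dim G}}.
\]
Both rings are domains.
\end{thm}

We first record some consequences of genericity. If $c=\max_{j,\alpha}|\RG{\alpha,x_j}|$, then $pc\le p-h-2+c$, so $c\le1-\delta$. For $\alpha>0$ we then get $p\RG{\alpha,x_{j-1}}\ge h+2-c\ge p\delta$. Thus $\delta\le\RG{\alpha,x_j}\le1-\delta$ for all $\alpha\in\Phi^+$. We measure depth in the $j$-th component using $x_j$. Then
\begin{equation}\label{eq:gap}
\text{every standard vector outside $\ft$ has depth of absolute value at least $\delta$.}
\end{equation}
Genericity also gives $p\ge2h+4$, and it forces $p$ to exceed the Coxeter number of each simple factor of $G$. So every root is nonzero on $\ft_\F$, and an element of $\ft_\F$ killed by all roots and all characters of $G$ is zero.

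\subsection{Breuil--Kisin modules}
Choose compatible $p$-power roots of $\pi$, and let $K_\infty$ be the field they generate. Let $S$ be a finite local $\cO$-algebra. Fontaine's equivalence attaches to $\rho:G_{K_\infty}\to G(S)$ an \'etale $\varphi$-module with $G$-structure $D(\rho)$. It is a $G$-torsor over $\prod_jS\DP v^{\wedge_p}$ with a Frobenius, where $\varphi(v)=v^p$.

Put $n_j=\dot s_j^{-1}v^{\mu_j}$ and $\varphi_j=\Ad(n_j)\circ\varphi$. For $A\in G(S\DP v^{\wedge_p})^\cJ$, let $D_A$ be the trivial torsor, with section $\beta=(\beta_j)$ and Frobenius $\varphi(\beta_{j-1})=\beta_jA_jn_j$. An isomorphism $D_A\simeq D_{A'}$ is a tuple $g$ with $A'=g\cdot A$, where
\[
(g\cdot A)_j=g_jA_j\,\varphi_j(g_{j-1})^{-1}.
\]
By the definition of $x$, the map $\varphi_j$ multiplies depths by $p$. In particular it preserves $\cI$.

For a complete local Noetherian $\cO$-algebra $S$ with finite residue field we have $S[v]^\wedge=S\DB v$. We call $A$ \emph{bounded} if $A_j\in G(S\DB v[1/Q_j])$ and $[A]\in M(\le\lam)(S)$. This property is stable under the action of $\cI(S)^\cJ$. If $S$ is flat and $A$ is bounded, the equations
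\begin{equation}\label{eq:xi}
\bfa_j+\xi_j=A_j*(\bfa_j+\xi^\varphi_j),\qquad\xi^\varphi_j=p\,\varphi_j(\xi_{j-1})
\end{equation}
have a unique solution with $\xi_j\in\iw^+\otimes S[1/p]\DB v$. Indeed, $\Ad(A_j)$ preserves the depth filtration over $S[1/p]\DB v$, so the solution is the $v$-adically convergent series
\begin{equation}\label{eq:series}
\xi=\sum_{n\ge0}\big(p\Ad(A)\varphi_\bullet\big)^n(A*\bfa-\bfa),\qquad\text{where }(\varphi_\bullet X)_j=\varphi_j(X_{j-1}).
\end{equation}
We call a bounded $A$ over $\cO'$ \emph{crystalline} if $[A_j]$ lies in $\Gr_{\lam_\sigma}$ at each $\pi_\sigma$, and each $Q_j\xi_j$ converges on the disc $|v|<|\pi|^{1/p}$. This property is also stable under $b\in\cI(\cO')^\cJ$, which replaces $\bfa+\xi$ by $b*(\bfa+\xi)$.

Let $u$ be a variable with $u^{e_L}=v$, and write $v^{x_j}=u^{e_Lx_j}$. Let $Q_L(u)$ be the Eisenstein polynomial of $\pi_L$; its components are the $Q_j(v)$. We use the following results about a lattice $V$ in a crystalline representation of $G_L$. Tate twists remove any restriction on the signs of the weights.

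\begin{itemize}
\item[(K1)] \cite[Proposition 2.1.12]{Kis06}, \cite[Theorem 1.2.1]{Kis10}. The \'etale $\varphi$-module of $V$ contains a unique finite free $W(k')\DB u$-lattice $\fM(V)$ on which Frobenius is an isomorphism after inverting $Q_L$. The functor $\fM$ is a tensor functor, exact away from the closed point. The fiber of $\fM(V)[1/p]$ at $u=0$ is $D_{\mathrm{cris}}(V[1/p])$, and the elementary divisors of Frobenius along $Q_L=0$ are given by the Hodge--Tate weights.
\item[(K2)] \cite[\S\S1.2--1.3]{Kis06}. Over the open unit disc, $\fM(V)$ carries a Frobenius-equivariant meromorphic connection. It is regular at $u=0$, and has at most simple poles, located at the zeros of the $\varphi^n(Q_L)$ for $n\ge0$.
\item[(K3)] \cite[Corollary 4.10]{GLS14}, in the form given in \cite[\S2.1]{Bar}. Let $\underline\zeta$ be a compatible system of primitive $p$-power roots of unity. For $g\in G_L$ we have
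\[
(g-1)\fM(V)\subset\fM(V)\otimes u\,\varphi^{-1}([\underline\zeta]-1)A_{\inf}\quad\text{inside }V\otimes W(\C_p^\flat).
\]
\end{itemize}

\begin{prop}\label{prop:kisin}
Let $\rho:G_K\to G(\cO')$ be potentially crystalline of type $(\lam,\tau)$. After enlarging $\cO'$, we have $D(\rho)\simeq D_A$ for a crystalline $A$.
\end{prop}
\begin{proof}
Apply (K1) to the composites of $\rho|_{G_L}$ with algebraic representations of $G$. We obtain $G$-torsors on the punctured spectrum of $\cO'\DB u$, one for each embedding of $k'$. They extend over the closed point by \cite[Th\'eor\`eme 6.13]{CTS}; this is the argument of \cite[Proposition 1.3.4]{Kis10}. By the uniqueness in (K1), they are stable under $\mathrm{Gal}(LK_\infty/K_\infty)=\mathrm{Gal}(L/K)$. Descending along $K'/K$ gives torsors $\fM_j$ over $\cO'\DB u$, equivariant for the action of $\mu_{e_L}$ on $u$. The action on the fiber at $u=0$ is given by $\tau$, so it is conjugate to the restriction of the cocharacter $-e_Lx_j$.

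As $p\nmid e_L$ and $G$ is smooth, after enlarging $\cO'$ there is a section $\beta_j^u$ of $\fM_j$ with $\zeta(\beta^u_j)=\beta^u_j\zeta^{-e_Lx_j}$ for $\zeta\in\mu_{e_L}$. Then $\beta_j=\beta^u_jv^{x_j}$ is invariant and trivializes $D(\rho)$. Write $\varphi(\beta^u_{j-1})=\beta_j^uC_j$ with $C_j\in G(\cO'\DB u[1/Q_j])$. We find $D(\rho)=D_A$ with
\begin{equation}\label{eq:C}
C_j\dot s_j=v^{x_j}A_jv^{-x_j}.
\end{equation}
Since $A_j$ is $\mu_{e_L}$-invariant, $C_j(0)\dot s_j$ centralizes $(e_Lx_j)(\mu_{e_L})$. This centralizer is connected, because the derived group is simply connected. It has no roots, by \eqref{eq:gap}. So it is $T$. Writing $C_j\dot s_j$ in the coordinates of the big cell, we see that $A_j\in G(E'\DB v)$ and $A_j(0)\in B(E')$. Hence $A_j\in G(\cO'\DB v[1/Q_j])$. By (K1) it lies in $\Gr_{\lam_\sigma}$ at $\pi_\sigma$, so $A$ is bounded.

Fix a faithful representation of $G$. In the frame $\beta^u$, write the connection of (K2) as $v\frac d{dv}+\Omega_j$. Then $\Omega_j$ vanishes at $u=0$, and Frobenius-equivariance says that $-\Omega_j=C_j*(-p\varphi(\Omega_{j-1}))$. These equations have only one formal solution vanishing at $u=0$. By \eqref{eq:xi} and \eqref{eq:C}, it is $\Omega_j=-\Ad(v^{x_j})\xi_j$. So (K2) shows that $Q_j\xi_j$ converges for $|v|<|\pi|^{1/p}$.
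\end{proof}

\subsection{Rigidity modulo $\varpi$}
The next two lemmas are versions of the uniqueness of Breuil--Kisin modules and of gauge bases in \cite[\S5]{LLHLM}; see \cite{Hje} for related results for reductive groups. We give proofs because we need the exact bound. By Lemma \ref{lem:bounds}, if $A$ is bounded and $\varpi S=0$, then $\Ad(A_j^{\pm1})$ lowers depth by at most $h$. Since $(p-1)\delta=h+1$, it follows that
\begin{equation}\label{eq:contract}
\text{$\Ad(A)\varphi_\bullet$ increases the depth of each element of $(\iw^+)^\cJ$ by at least $1$.}
\end{equation}

\begin{lemma}\label{lem:unique}
\begin{enumerate}
\item If $A$ and $g\cdot A$ are bounded over $\overline\F$, then $g\in\cI(\overline\F)^\cJ$.
\item If $\rhobar$ is tame and $D(\rhobar)\simeq D_A$ with $A$ bounded over $\F$, then $D(\rhobar)\simeq D_{\Abar}$ for a bounded $\Abar$ with $\Abar_j\in T(\F)z_j$ and $z_j\in\widetilde W$.
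\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $A'=g\cdot A$. Let $c$ be the largest amount by which some $\Ad(g_j)$ lowers depth. The corresponding number for the $\varphi_j(g_{j-1})$ is $pc$. Since $\varphi_j(g_{j-1})=A_j'^{-1}g_jA_j$, we get $pc\le c+2h$. Hence $c<2\delta$.

For a character $\chi$ of $G$, Lemma \ref{lem:bounds}(2) gives $\mathrm{ord}_v\chi(g_j)=p\,\mathrm{ord}_v\chi(g_{j-1})$, so these orders vanish. As the derived group is simply connected, $g_j\in\cI w\cI$ with $w$ in the non-extended affine Weyl group. If $w\ne1$, it takes some standard vector of positive depth to one of negative depth. Then $c\ge2\delta$ by \eqref{eq:gap}. So $w=1$.

(2) We first show that each $[A_j]$ is $T$-fixed. An unramified extension of $K$ only repeats the tuple $(A_j,s_j,\mu_j)_j$. So for this purpose we may extend $K$ and $\F$ and assume that $\rhobar$ is valued in $T$. Then $D(\rhobar)$ has a trivialization with Frobenius in $T(\overline\F\DP v)^\cJ$, and the constant elements of $T(\overline\F)$ are automorphisms. Let $g$ be the change from this trivialization to that of $D_A$. By (1), $g_jT(\overline\F)g_j^{-1}\subset\cI$. So $[g_j]$ is $T$-fixed, that is, $g_j\in\cI\widetilde W$. It follows that $A=b\cdot A'$ with $b\in\cI^\cJ$ and with $A'_j$ normalizing $T$. By \eqref{eq:contract}, applied to root subgroups, $A'_j\varphi_j(b_{j-1})A_j'^{-1}\in\cI$. Hence $[A_j]=[A'_j]$ is $T$-fixed.

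Over the original fields we can now write $A=b\Abar$, where $\Abar_j\in T(\F)z_j$ and $b_j\in\cI(\F)$ has $b_j(0)\in U$. Put $\Theta=\Ad(\Abar)\varphi_\bullet$. By \eqref{eq:contract}, the product $g=b\,\Theta(b)\,\Theta^2(b)\cdots$ converges, and $g\cdot\Abar=A$.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $\Abar$ be as in Lemma \ref{lem:unique}(2), and let $X\in\fg(\F\DP v)^\cJ$. If $A=(1+\eps X)\cdot\Abar$ is bounded over $\F[\eps]$, then $X\in\iw^\cJ$.
\end{lemma}
\begin{proof}
We have $A_j=\Abar_j(1+\eps Z_j)$ with $Z_j=\Ad(\Abar_j^{-1})X_j-\varphi_j(X_{j-1})$. We claim that $Z_j$ has depth at least $-h$. By boundedness, $\ad(Z_j)\Ad(\Abar_j^{-1})$ lowers depth by at most $h$. Applying this to $\ft$ proves the claim for the root components of $Z_j$.

Let $Z_j^0$ be the torus component and let $\alpha$ be a root. On the two root spaces that it maps to those of $\pm\alpha$, the operator $\Ad(\Abar_j^{-1})$ changes depth by opposite amounts. So it does not increase depth on one of them. Testing on that root space shows that $\RG{\alpha,Z^0_j}$ has a pole of order at most $h$. By Lemma \ref{lem:bounds}(2), $\RG{\chi,Z_j^0}$ has no pole for any character $\chi$ of $G$. The claim follows from the last sentence of \S\ref{sub:types}.

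Suppose that the least depth occurring in $X$ is $-c<0$. The formula for $Z_j$ gives $pc\le c+h$. So $c<\delta$, contrary to \eqref{eq:gap}.
\end{proof}

\subsection{An embedding of the deformation space}
Let $\rhobar$ be tame, with $R=R^{\lam,\tau}_{\rhobar}\neq0$. By Proposition \ref{prop:kisin} and Lemma \ref{lem:unique}, after enlarging $E$ we can fix $\Abar$ and $z$ as above, and an isomorphism $\overline\imath:D_{\Abar}\simeq D(\rhobar)$.

We view formal schemes as functors on local $\cO$-algebras $S$ of finite cardinality. A hat on a group denotes the kernel of reduction modulo $\fm_S$. Put $\cI^-(S)=\{g\in G(S[v^{-1}]):g(\infty)\in\overline B\}$. Its Lie algebra is spanned by the standard vectors of depth $\le0$. Let $\cD(S)$ be the set of triples $(A,\rho_\infty,\imath)$, where
\begin{itemize}
\item $A\in\widehat\cI^-(S)^\cJ\Abar$ is bounded (we lift $\Abar$ using Teichm\"uller representatives);
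\item $\rho_\infty:G_{K_\infty}\to G(S)$ lifts $\rhobar|_{G_{K_\infty}}$;
\item $\imath:D_A\simeq D(\rho_\infty)$ lifts $\overline\imath$.
\end{itemize}
For fixed $A$, the pairs $(\rho_\infty,\imath)$ form a $\widehat G(S)$-torsor. The formal loop group is the product $\widehat\cI\cdot\widehat\cI^-$, and the two factors meet in $\widehat T$. So for fixed $[A]$, the possible $A$ form a $\widehat T(S)^\cJ$-torsor. Trivializing these torsors gives
\begin{equation}\label{eq:D}
\cD\simeq\Spf\widehat\cO_{M(\le\lam),z}\times\widehat T^\cJ\times\widehat G,
\end{equation}
where the first projection is $[A]$. A point of $\cD$ over a complete local Noetherian ring $S$ gives a bounded $A$ over $S$: the point $[A]$ has a bounded representative, from which $A$ differs by an element of $\cI(S)^\cJ$.

The group $\widehat T^\cJ$ acts freely on $\cD$ by change of trivialization, and it fixes $\rho_\infty$. Choose functions on $\cD$ that restrict to coordinates on the orbit of the closed point, and let $\cD_0$ be their zero locus. By the formal inverse function theorem, $\widehat T^\cJ\times\cD_0\simeq\cD$. Let $R_\infty$ be the profinite $\cO$-algebra that pro-represents lifts of $\rhobar|_{G_{K_\infty}}$.

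\begin{prop}\label{prop:embed}
The map $\cD_0\to\Spf R_\infty$ is a closed immersion. The restriction map $\Spf R\to\Spf R_\infty$ factors through a closed immersion $\Spf R\to\cD_0$. At each $\cO'$-point of $\widehat T^\cJ\times\Spf R\subset\cD$, the tuple $A$ is crystalline.
\end{prop}
\begin{proof}
\emph{Step 1.} A tangent vector of $\cD$ along which $\rho_\infty$ is constant has the form $(1+\eps X)\cdot(\Abar,\rhobar,\overline\imath)$. By Lemma \ref{lem:tangent}, $X=X^0+X^+$ with $X^0\in\ft^\cJ$ and $X^+\in(\iw^+)^\cJ$. The condition $A\in\widehat\cI^-\Abar$ says that $X^+=\Ad(\Abar)\varphi_\bullet X^+$, so $X^+=0$ by \eqref{eq:contract}. Thus the vector is tangent to the $\widehat T^\cJ$-orbit. So $\cD_0\to\Spf R_\infty$ is injective on tangent spaces, and is a closed immersion.

\emph{Step 2.} Let $\rho$ be an $\cO'$-point of $R$, and take a crystalline $A$ as in Proposition \ref{prop:kisin}. By Lemma \ref{lem:unique}(1), after acting by $\cI(\cO')^\cJ$ we may assume that $A$ lifts $\Abar$ and that $D_A\simeq D(\rho)$ lifts $\overline\imath$. By \eqref{eq:contract}, the operator $1-\Ad(\Abar)\varphi_\bullet$ is bijective on $(\iw^+)^\cJ$ over the residue field. So we can remove the part of $A\Abar^{-1}$ of positive depth, modulo successive powers of $\fm_{\cO'}$, by acting by $\widehat\cI^\cJ$. In the limit we obtain a point of $\cD$ above $\rho|_{G_{K_\infty}}$ with crystalline $A$.

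Hence the ideal of $\cD_0$ in $R_\infty$ vanishes at all $\cO'$-points of $R$, and $\Spf R$ maps to $\cD_0$. The points of $\cD$ above $\rho|_{G_{K_\infty}}$ form one $\widehat T^\cJ$-orbit, which gives the last assertion.

\emph{Step 3.} It remains to show that a tangent vector $(1+\eps c)\rhobar$ of $\Spf R$ with $c|_{G_{K_\infty}}=0$ is zero. We begin with a Kummer theory argument, as in \cite[Lemma 5.4.2]{GLS15}. Let $L'/K$ be a finite tame Galois extension that contains $L(\zeta_p)$ and over which $\rhobar$ is trivial. Put $L'_n=L'(\pi^{1/p^n})$. Modulo $p$-th powers, the kernel of $L_n'^\times\to L_{n+1}'^\times$ is generated by $\pi^{1/p^n}$, whose valuation in $L'_n$ is prime to $p$. For $n\ge1$, elements of $L'$ have valuation divisible by $p$ in $L'_n$. So an element of $L'^\times$ that becomes a $p$-th power in $L'K_\infty$ already does so in $L'_1$.

It follows that the homomorphism $c|_{G_{L'}}$ equals $\kappa\cdot X$, where $\kappa:G_{L'}\to\F_p$ is the Kummer character of $\pi$ and $X\in\fg_\F$. Since $c(\gamma g\gamma^{-1})=\Ad(\rhobar(\gamma))c(g)$ for $g\in G_{L'}$ and $\gamma\in G_K$, the group $G_K$ acts on $X$ by $\overline\chi_{\mathrm{cyc}}$. As $G_K=G_{L'}G_{K_\infty}$, it suffices to prove that $X=0$.

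\emph{Step 4.} The map $R\to\F[\eps]$ factors through a finite flat quotient $S$ of $R$, namely its image in a finite product of rings $\cO'$. Fix a closed embedding $G\subset\GL_n$. Over $S$ we have a lattice in a crystalline representation of $G_L$, and a bounded tuple $A$. By \eqref{eq:C} and the uniqueness in (K1), the frame $\beta^u=\beta v^{-x}$ is a basis of the corresponding Breuil--Kisin module. Normalize the valuation of $\C_p^\flat$ by $\val(v)=1$. By (K3), after reduction to $\F[\eps]$, each $g\in G_L$ acts on $\beta^u$ by a matrix $M_g$ with $\val(M_g-1)>e/(p-1)$.

By Step 1 our tangent vector is zero in $\cD_0$, so the frame $\beta^u$ is constant along it. Therefore $M_g=(1+\eps c(g)^u)\overline M_g$, where the superscript $u$ denotes coordinates in the frame $\beta^u$. We deduce that $\val(X^u)>e/(p-1)$.

Suppose that $X\ne0$. Since $X$ is fixed by Frobenius, $X^u=\Ad(C)\varphi(X^u)$. The entries of $\Ad(C)$ have valuation at least $-h$, so $\val(X^u)\le h/(p-1)<\delta$. The \'etale $\varphi$-module of $\F_p(-1)$ provides $y\in\C_p^\flat$ of valuation $e/(p-1)$ on which $G_{K_\infty}$ acts by $\overline\chi_{\mathrm{cyc}}$. Then $X\otimes y^{-1}$ is $G_{K_\infty}$-invariant, so in the frame $\beta$ it is an element of $\fg(\F\DP v)^\cJ$. Its depth is $\val(X^u)-e/(p-1)$, which lies strictly between $0$ and $\delta$. This contradicts \eqref{eq:gap}.
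\end{proof}

\subsection{The monodromy condition}
The term $\xi^\varphi$ in \eqref{eq:xi} is the difference between the condition coming from $p$-adic Hodge theory and the condition of Lemma \ref{lem:fixed}. It is estimated in \cite[\S7.1]{LLHLM}. We use the simple pole condition to obtain a sharper estimate, and then remove the term by a gauge transformation.

\begin{prop}\label{prop:straighten}
Let $S$ be a reduced flat complete local Noetherian $\cO$-algebra with residue field $\F$. Let $A$ be bounded over $S$ and crystalline at every $\cO'$-point. Then there is $\Xi\in\cI(S)^\cJ$ with $\Xi\equiv1\pmod\varpi$ and $[A\Xi]\in M(\lam,\nabla_\bfa)(S)$.
\end{prop}
\begin{proof}
Let $\val$ be the $\varpi$-adic order function on $S[1/p]$, normalized by $\val(\pi_\sigma)=1$. For a series $X=\sum_bX_b\,b$ in the standard vectors $b$, and for $r>0$, put
\[
w_r(X)=\inf_b\big(\val(X_b)+r\cdot\mathrm{depth}(b)\big).
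\]
For tuples we take the minimum over $j$. We have $w_r(\varphi_jX)=w_{pr}(X)$. If $r\ne1$ and $w_r(X)>-\infty$, then multiplication by $Q_j$ or $\Pi_j$ adds exactly $\min(r,1)$ times its degree to $w_r(X)$. By Lemma \ref{lem:bounds}, the operator $\Pi_j\Ad(A_j)$ does not decrease $w_r$, and $w_r(Q\Pi(A*\bfa-\bfa))\ge r\delta$.

\emph{Step 1: convergence.} For $r>1$, the $n$-th term of \eqref{eq:series} has $w_r\ge p^nr\delta-(n+1)h-e$. So $w_r(\xi)>-\infty$ for $r>1$, and $w_r(\xi^\varphi)>-\infty$ for $r>1/p$. We have
\begin{equation}\label{eq:cleared}
Q\Pi\,\xi=Q\Pi\,(A*\bfa-\bfa)+Q\Pi\Ad(A)\xi^\varphi .
\end{equation}
The right side has $w_r>-\infty$ for all $r>1/p$, so we may divide it by $\Pi$ with remainder. The remainder is a polynomial that vanishes at every $\cO'$-point of $S$, because $A$ is crystalline there. So it is zero, and $w_r(Q\xi)>-\infty$ for all $r>1/p$.

\emph{Step 2: the estimate.} Take $r=1/(p-1)$. Then $1/p<r<1<pr$ and $rh<\delta$. Put $c=w_r(Q\xi)$. Since $\val(p)=e$ and $Q\xi$ has depth at least $\delta$,
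\[
w_r(\xi^\varphi)=e+w_{pr}(\xi)=w_{pr}(Q\xi)\ge c+(p-1)r\delta=c+\delta .
\]
Now \eqref{eq:cleared} gives $c+rh\ge\min(r\delta,\,c+\delta)$. As $rh<\delta$ and $c>-\infty$, this forces $c\ge r\delta-rh$. Hence $w_r(\xi^\varphi)\ge r(p\delta-h)$. Since $\xi^\varphi$ has depth at least $p\delta$,
\[
w_1(\xi^\varphi)\ge w_r(\xi^\varphi)+(1-r)p\delta\ge p\delta-rh>(p-1)\delta=h+1 .
\]
Let $\xi'_j$ be the remainder of $\xi_j^\varphi$ modulo $\Pi_j\iw^+$, written in the standard vectors of depth in $(0,\deg\Pi_j]$. All roots of $\Pi_j$ have valuation $1$, so $w_1(\xi'_j)\ge w_1(\xi^\varphi_j)>h$. Therefore every coefficient of $\xi'_j$ lies in $\varpi S$.

\emph{Step 3: the gauge transformation.} We construct $\Xi_j\in\cI(S)$ with $\Xi_j\equiv1\pmod\varpi$ and
\begin{equation}\label{eq:Xi}
\Xi_j*\bfa_j\equiv\bfa_j+\xi'_j\pmod{\Pi_j\iw^+}.
\end{equation}
The element $1$ is a solution modulo $\varpi$. Suppose that $\Xi_j$ is a solution up to an error $\varpi^nZ$, with $n\ge1$ and $Z\in\iw^+$. By Lemma \ref{lem:partial}, there is $X\in\iw^+$ with $\partial_{\bfa_j}X\equiv-Z\pmod{\Pi_j\iw^+}$. Multiply $\Xi_j$ on the left by an element of $\cI(S)$ congruent to $1+\varpi^nX$ modulo $\varpi^{n+1}$. This changes $\Xi_j*\bfa_j$ by $\varpi^n\partial_{\bfa_j}X$ modulo $\varpi^{n+1}$, and so gives a solution modulo $\varpi^{n+1}$. The process converges.

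At an $\cO'$-point of $S$, equations \eqref{eq:xi} and \eqref{eq:Xi} give
\[
(A_j\Xi_j)*\bfa_j=\bfa_j+\xi_j+\Pi_j\Ad(A_j)Z_j,
\]
with $Z_j$ holomorphic on $|v|<|\pi|^{1/p}$. The right side has at most simple poles at the $\pi_\sigma$. By Lemma \ref{lem:fixed}, $[A\Xi]$ lies in $M(\lam,\nabla_\bfa)$ at every $\cO'$-point, and hence over $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Spf S=\widehat T^\cJ\times\Spf R$, so that $S$ is a power series ring over $R$ in $f\dim T$ variables. By Proposition \ref{prop:embed}, we have a closed immersion $\Spf S\to\cD$, and Proposition \ref{prop:straighten} applies to the corresponding $A$. In the decomposition \eqref{eq:D}, replace the first coordinate $[A]$ of this map by $[A\Xi]$. The new map agrees with the old one modulo $\varpi$, so it is still a closed immersion. Its first coordinate factors through $M(\lam,\nabla_\bfa)$. Thus $z\in M(\lam,\nabla_\bfa)(\F)$, and we obtain a surjection
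\[
\widehat\cO_{M(\lam,\nabla_\bfa),z}\DB{X_1,\dots,X_{f\dim T+\dim G}}\twoheadrightarrow S .
\]
Both rings have dimension $1+d_\lam+f\dim T+\dim G$. The source is a domain by Theorem \ref{thm:A}. So the surjection is an isomorphism.
\end{proof}

\section{Optimality of the genericity bound}\label{sec:sharp}

The examples use a phenomenon that is familiar for $\GL_2$: there are two ordinary components when two characters of $\rhobar$ differ by a nontrivial unramified character.

\begin{proof}[Proof of Theorem \ref{thm:C}]
We view $G$ inside $\GL_n$, so that $\lam=(\lam_1\ge\dots\ge\lam_n)$ and $h=\lam_1-\lam_n\ge1$. Since $p\ge n(h+1)$, there is $\mu\in X_*(T)$ with
\[
\mu_i-\mu_{i+1}\ge h+1,\qquad\mu_1-\mu_n=p-1-h .
\]
For $\GSp_4$, take $\mu_1-\mu_2=\mu_3-\mu_4=h+1$. Let $\omega$ be the Teichm\"uller lift of $\overline\chi_{\mathrm{cyc}}$. The type $\tau=\tau(1,\mu)=\bigoplus_i\omega^{-\mu_i}$ is $h$-generic, and its $n$ characters are distinct.

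For $t\in T(\cO)$, the representation $\rho_t=\bigoplus_i\cyc^{-\lam_i}\omega^{-\mu_i}\mathrm{ur}(t_i)$ is valued in $T$ and is potentially crystalline of type $(\lam,\tau)$. Here $\mathrm{ur}(t_i)$ is the unramified character that sends a geometric Frobenius to $t_i$. Choose $t$ with $t_1\not\equiv t_n\pmod\varpi$, and let $\rhobar$ be the reduction of $\rho_t$. Let $w\in W$ be the reflection that exchanges the first and last coordinates. Since $(\lam_1+\mu_1)-(\lam_n+\mu_n)=p-1$, the representation $\rho'=\dot w\rho_{w(t)}\dot w^{-1}$ also lifts $\rhobar$. So $\rho_t$ and $\rho'$ are two $\cO$-points of $R=R^{\lam,\tau}_{\rhobar}$.

The modules $D_{\mathrm{cris}}$ over $\Q_p(\zeta_p)$ form a family over $R[1/p]$ \cite[Theorem 2.5.5]{Kis08}. Frobenius acts on the line where inertia acts by $\omega^{-\mu_n}$. Write its eigenvalue as $p^{\lam_n}\gamma$, with $\gamma\in R[1/p]$. All Hodge--Tate weights are at least $\lam_n$, so weak admissibility shows that $\gamma$ is integral at every $\cO'$-point. Hence $\gamma$ lies in the normalization of $R$ \cite[Proposition 7.3.6]{dJ}.

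If $R$ were a domain, its normalization would be local. The values of $\gamma$ at any two $\cO$-points would then be congruent modulo $\varpi$. But its values at $\rho_t$ and $\rho'$ are $ct_n$ and $ct_1$, for the same unit $c$. So $R$ is not a domain.
\end{proof}

\end{document}
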